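\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[sc]{mathpazo}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\w}{\mathsf w}
\newcommand{\f}{\mathsf f}
\newcommand{\p}{\mathsf p}
\newcommand{\vv}{\mathsf v}
\newcommand{\bd}{\mathbf d}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\LL}{\langle\!\langle}
\newcommand{\RR}{\rangle\!\rangle}

\title{\bf Quasi-modularity for Genus One Fibrations via Stable Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

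\begin{document}
\maketitle

\begin{abstract}
We prove that the Gromov--Witten correlation functions of a flat genus one fibration, with irreducible nodal singular fibres in codimension one, are meromorphic quasi-modular forms. This holds in every genus and over every curve class of the base. The dimension is arbitrary, no section is required, and there is no bound on the degree of a multisection.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the Gromov--Witten (GW) theory of a variety fibred in curves of genus one is modular in the K\"ahler parameter of the fibre. We study this prediction for pairs $(\pi:X\to B,\,L)$ subject to three conditions:
\begin{enumerate}
\item[(1)] The map $\pi$ is a flat morphism of smooth complex projective varieties, and its general fibre is a connected curve of genus one.
\item[(2)] Over an open set $B^\circ$ whose complement has codimension at least two, each fibre is smooth or is an irreducible nodal curve.
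\item[(3)] The line bundle $L$ is $\pi$-ample. Its degree on the fibres is denoted by $N$.
\end{enumerate}
Nothing more is assumed about the fibres outside $B^\circ$. Examples include smooth Weierstrass models with reduced discriminant over any base, and the Calabi--Yau threefolds with an $N$-section whose discriminant has generic fibre $I_1$.

\subsection*{GW correlation functions}

Define a class and an operator on $H^*(X)$ by
\[
\w=\frac1N\Big(L-\frac1{2N}\pi^*\pi_*(L^2)\Big),\qquad \f=\pi^*\pi_* .
\]
The class $\w$ does not change if $L$ is replaced by a power. Since $\pi_*\w=1$ and $\pi_*\w^2=0$, the operators
\[
\p_0=\f\,\w,\qquad \p_2=\w\,\f,\qquad \p_1=1-\p_0-\p_2
\]
are complementary projectors. A class in the image of $\p_j$ is said to have \emph{weight} $j$. Let $n\ge1$ and $2g-2+n>0$, and let $\psi_j$ be the ancestor class pulled back from $\overline{\mathcal M}_{g,n}$. For a numerical curve class $\bd$ on $B$, the \emph{correlation function} is
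\begin{equation}\label{corr}
\LL\alpha_1\psi_1^{\ell_1},\dots,\alpha_n\psi_n^{\ell_n}\RR_{g,\bd}
=\sum_{\pi_*\beta=\bd}\langle\alpha_1\psi_1^{\ell_1},\dots,\alpha_n\psi_n^{\ell_n}\rangle^X_{g,\beta}\;q^{\w\cdot\beta},
\qquad q=e^{2\pi\sqrt{-1}\tau}.
\end{equation}

\subsection*{The modularity conjecture}

When $B$ is a point, \eqref{corr} is quasi-modular by Okounkov--Pandharipande \cite{OkP}. Shen and Zhou \cite{SZ} used the analogous property of elliptic orbifold curves, together with the Ramanujan identities, to continue GW theory to the Landau--Ginzburg point. Their work shows that modularity is what makes the theory global. For the quintic threefold, an all-genus Landau--Ginzburg/Calabi--Yau correspondence has now been obtained from its gauged linear sigma model \cite{GJR}.

For fibrations with a section, quasi-modularity was predicted in physics \cite{AS,HKK}. Oberdieck and Pixton \cite{OP1,OP2} conjectured it in all dimensions and proved special cases, among them the rational elliptic surface. Cota, Klemm and Schimannek \cite{CKS} extended the prediction to Calabi--Yau threefolds with only an $N$-section, where the group is $\Gamma_1(N)$; see \cite{KSS} for $N=5$. Pioline and Schimannek \cite{PS} derive it from the conjectural wave-function property of the partition function. To our knowledge no general proof has appeared.

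There are two obstacles. The singular fibres can be complicated. Moreover, for $N\ge6$ a genus one curve of degree $N$ has no normal form of complete intersection or Pfaffian type, so no gauged linear sigma model is at hand.

\subsection*{Quasi-modularity via a Fano variety}

Let $\Gamma^1(N)<\mathrm{SL}_2(\Z)$ consist of the matrices whose first row is $(1,0)$ modulo $N$. In the variable $\tau/N$ it becomes $\Gamma_1(N)$. A \emph{meromorphic quasi-modular form} of weight $\mathrm{wt}$ and character $\chi$ is a finite sum $\sum f_jE_2^j$, where $f_j$ is a modular form of weight $\mathrm{wt}-2j$ and character $\chi$ that is meromorphic on the upper half-plane and at the cusps.

\begin{thm}\label{main}
Let $(\pi,L)$ satisfy \textup{(1)--(3)}. For every $\bd$ there is a character $\chi_\bd$ of $\Gamma^1(N)$, trivial on $\Gamma(2N^2)$, with the following property. If $\alpha_j$ has weight $\mathrm{wt}_j$, then \eqref{corr} is the $q$-expansion of a meromorphic quasi-modular form for $\Gamma^1(N)$, of character $\chi_\bd$ and weight
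\[
\mathrm{wt}=2g-2+\sum_j\mathrm{wt}_j .
\]
\end{thm}

The divisor and dilaton equations give the following consequence.

\begin{cor}
If moreover $X$ is a Calabi--Yau threefold, and $\bd\neq0$ or $g\ge2$, then $\sum_{\pi_*\beta=\bd}N_{g,\beta}\,q^{\w\cdot\beta}$ is a meromorphic quasi-modular form for $\Gamma^1(N)$ of weight $2g-2$ and character $\chi_\bd$.
\end{cor}

Thus the conjectured continuation and transformation law hold for every $N$. In particular, the Cayley transformation of \cite{SZ} applies to \eqref{corr} at each point where the $f_j$ are regular. The conjectures assert further that there are no poles in the upper half-plane and that a holomorphic anomaly equation holds. We do not prove these two assertions.

The proof has four steps.
\begin{itemize}
\item From Thaddeus's stable pairs we build a Fano variety $W$ with a $\C^*$-action. Its fixed locus contains many copies of a given genus one curve of degree $M$.
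\item We deform the quantum cohomology of $W$ in a nilpotent direction. The Ramanujan identities then show that $E_4$ and $E_6$ are regular on its spectral curve. This bounds the degree of a certain function field $\F$ over $\C(j)$.
\item We take $W$ over the generic point of $B$ and extend it to a smooth model, with no positivity along the singular fibres. Localization shows that the correlation functions of $X$ are controlled by $\F$ all the same.
\item The rational elliptic surface shows that $\F$ contains the function field of $\Gamma^1(M)$. The bound is less than twice the degree of that field, so the two fields agree.
\end{itemize}
The idea of deducing finiteness from localization on an auxiliary space of Fano type is due to Chang, Guo and Li \cite{CGL}. Our nilpotent class is the analogue of the class $\gamma$ in the quantum cohomology of moduli spaces of bundles \cite{Mu}.

\subsection*{Outline of the paper}

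Section \ref{sec2} recalls localization and constructs $W$ and its relative model. Section \ref{sec3} proves the degree bound. Section \ref{sec4} passes from the fibre to the fibration and proves Theorem \ref{main}. A computation with theta series is given in Appendix \ref{app}.

\section{Equivariant GW theory and stable pairs}\label{sec2}

\subsection{Review on localization}

Let $T=\C^*$ act on a smooth projective variety $Y$, and write $H_T^*(\pt)=\C[\lambda]$. All degrees are complex degrees. We absorb the Novikov variables $Q_a$ into the base point $t=\sum\xi_a\log Q_a+t'$. Here $\xi_a\in H^2_T(Y)$, and $t'$ is an even formal deformation. Write $\langle\cdots\rangle^t_g$ for the ancestor correlators at $t$ and $\star$ for the quantum product. A derivation $\partial$ of the parameters gives the operator
\[
\nabla_\partial=\partial-z^{-1}(\partial t)\star{} .
\]
The standard fundamental solution of $\nabla$ is denoted by $S^Y_t(z)$.

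\begin{prop}\label{loc}
Let $\iota:F\to Y$ be a fixed component, and let $x$ run over the equivariant Chern roots of its normal bundle. There are an even class $\sigma_F$ on $F$ and an even operator $R_F(z):H^*(F)\to H_T^*(Y)[[z]]$, given by series in $Q$ and $t'$ over $\C[\lambda^{\pm1/2}]$, with leading terms
\[
\sigma_F=t|_F-\sum_x(x\log x-x)+\cdots,\qquad R_F(0)=\iota_*\prod_x x^{-1/2}+\cdots .
\]
Put $R_F^{-1}=R_F(-z)^*$ and $\Pi_F=R_FR_F^{-1}$. They have the following properties.
\begin{enumerate}
\item[(a)] The operators $\mathbf R=\bigoplus R_F$ and $\bigoplus R_F^{-1}$ are mutually inverse. The operator $R_F$ is homogeneous, and it intertwines the quantum connections at $\sigma_F$ and at $t$. Apart from its logarithms, $\sigma_F$ is homogeneous of degree one.
\item[(b)] One has $S^Y_t\iota_*\Delta_F=R_FS^F_{\sigma_F}$, where $\Delta_F$ is the quantum Riemann--Roch operator of the normal bundle. This identity and the regularity of $R_F$ at $z=0$ determine $\sigma_F$ and $R_F$ order by order.
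\item[(c)] The correlators of $Y$ are Givental's sums over stable graphs. A leg carries $\mathbf R^{-1}(\psi)$, an edge carries $\big(1-\mathbf R^{-1}(\psi)\mathbf R^{-1}(\psi')^*\big)/(\psi+\psi')$, and a vertex on $F$ carries
\begin{equation}\label{vertex}
\vv^{2-2g-n}\sum_{l\ge0}\frac1{l!}\big\langle a_1,\dots,a_n,\mathsf T(\psi)^{\otimes l}\big\rangle_g^{\sigma_F},
\qquad \mathsf T(z)=z\big(1-\vv^{-1}R_F^{-1}(z)1\big).
\end{equation}
Here $\vv$ is any scalar with the same leading term as the $H^0$-component of $R_F^{-1}(0)1$.
\item[(d)] For $t'=0$ there is a homogeneous matrix $\mathsf S$, whose Novikov coefficients are polynomials in $\lambda$ and $z$, such that
\[
\mathsf S\,e^{z\partial_\lambda}\circ R_F=\mathsf m_F\,R_F\circ\exp(z\nabla_{\partial_\lambda}).
\]
Here $\mathsf m_F$ is a Novikov monomial and $\nabla_{\partial_\lambda}=\partial_\lambda-z^{-1}(\partial_\lambda\sigma_F)\star{}$.
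\end{enumerate}
\end{prop}

\begin{proof}
Parts (a)--(c) are Givental's form \cite{Giv} of virtual localization \cite{GP}. We use the argument of \cite[\S\S2--3]{CGT}, which is written for toric bundles, and recall why it needs no hypothesis on the orbits.

In a fixed stable map, consider the maximal connected subcurves mapping to $Y^T$ that survive stabilization or carry a descendant marking. Cut at the nodes where they meet covers of orbit closures. The smoothing parameter of such a node always has nonzero weight. Hence the fixed locus, its virtual class and its normal bundle factor there.

The chosen subcurves give the theory of $F$ twisted by the inverse Euler class of its normal bundle. The remaining pieces are rational trees with one or two ends. They are never evaluated: the same cutting of the genus zero functions expresses their sums through $\mathbf R$. The descendant--ancestor formula and quantum Riemann--Roch \cite{CG} then remove the twist.

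For (d), \cite[Theorem 3.14]{Ir} says that $S_t^Y$ conjugates the shift operator $\mathsf S e^{z\partial_\lambda}$ to an explicit operator on each fixed component. The operator $\Delta_F$ is a product of Stirling series. By the functional equation of the Gamma function, it conjugates that explicit operator to $\mathsf m_Fe^{z\partial_\lambda}$. Now apply (b).
\end{proof}

\begin{lem}\label{projector}
Suppose that $\mathsf A=(\partial t)\star{}$ and $\Pi_F(0)$ have entries in a $\partial$-stable ring $\cS$. Suppose also that $\operatorname{ad}\mathsf A$ is invertible over $\cS$ on the blocks that are off-diagonal for $\Pi_F(0)$. Then $\Pi_F$ has entries in $\cS[[z]]$.
\end{lem}

\begin{proof}
Use induction on the power of $z$. The equation $z\partial\Pi_F=[\mathsf A,\Pi_F]$ gives the off-diagonal blocks, and $\Pi_F^2=\Pi_F$ gives the diagonal ones.
\end{proof}

\subsection{A Fano variety attached to a genus one curve}

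Let $C$ be a smooth curve of genus one with a line bundle $L$ of degree $M\ge7$. Put
\[
k=\lfloor (M-1)/2\rfloor,\qquad r=3k+1-M .
\]
Let $W_1$ be the blow-up of $\PP(H^0(L)^\vee\oplus\C^r)$ along $C\subset\PP H^0(L)^\vee$. Write $\mathsf H$ for the hyperplane class and $\mathsf E$ for the exceptional divisor, and put $\mathsf D=\mathsf H-\mathsf E$. Then
\begin{equation}\label{anticanonical}
-K_{W_1}=3\mathsf E+(3k+1)\mathsf D .
\end{equation}
The coordinates $w_1,\dots,w_r$ of $\C^r$ are sections of $\mathsf D$. Let $T$ act on $\C^r$ with weights $m_1,\dots,m_r$ that are distinct primes greater than $3k+1$. The $i$-th coordinate direction gives a fixed component $C_i\cong C$ in $\mathsf E\cap\{w_i\ne0\}$. Its normal eigenbundles of weights $m_i$ and $-m_i$ have degrees $M$ and $2M$, and the others are trivial.

\begin{prop}\label{fano}
The anticanonical model $W$ of $W_1$ is a smooth Fano variety, and it varies in a smooth projective family with $(C,L)$. It agrees with $W_1$ in codimension one and contains each open set $\{w_i\neq0\}$ of $W_1$. The weights of $-K_W$ on distinct fixed components are distinct, and
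\[
\dim H^{\rm odd}(W)=k^2(k+1).
\]
\end{prop}

\begin{proof}
Consider pairs $(E,\varphi)$, where $E$ is a rank two bundle of determinant $L$ and $0\neq\varphi\in H^0(E)$. For $0\le\kappa<M/2$, such a pair is $\kappa$-semistable if the line subbundle containing $\varphi$ has degree at most $\kappa$ and every other one has degree at most $M-\kappa$. We use the following results of Thaddeus \cite[\S\S1--3, 5]{Th}, whose parameter is $M/2-\kappa$.
\begin{itemize}
\item The semistable pairs form a smooth stack. They are the GIT semistable points of one projective parameter space, for the linearization $\mathsf E+\kappa\mathsf D$. Here $\mathsf E$ is the divisor where $\varphi$ has a zero, and $\mathsf D^{-1}$ is the determinant of a fibre of $E$. For $\kappa<0$ nothing is semistable.
\item For $0<\kappa<1$ the quotient is $\PP H^1(L^{-1})=\PP H^0(L)^\vee$. For $1<\kappa<2$ it is the blow-up along $C$, and $\mathsf D$, $\mathsf E$ have their previous meaning.
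\item The only semistable pairs with automorphisms are $\mathcal O(Z)\oplus L(-Z)$, with the canonical section of $\mathcal O(Z)$, where $Z\in\mathrm{Sym}^lC$ and $\kappa=l$. Their automorphism group is $\C^*$. It acts with weight $-1$ on $\mathsf D$, and with weights $-1$ and $1$ on the normal spaces $H^1(L^{-1}(2Z))$ and $H^0(L(-Z)|_Z)$.
\end{itemize}
Thaddeus has a standing assumption that the genus is at least two. It is not used for these statements, and the construction also works over a base.

Let $W(\kappa)$ be the GIT quotient of the total space of $\mathsf D^{\oplus r}$, with the same linearization. It is projective. Decompose invariant sections by their degree in the fibre coordinates $w$. This shows that $(E,\varphi,w)$ is semistable exactly when the pair is $\kappa$-semistable, or when $w\ne0$ and the pair is $\kappa'$-semistable for some $\kappa'\le\kappa$. For $\kappa\notin\Z$ all stabilizers are therefore trivial, and $W(\kappa)$ is smooth.

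For $0<\kappa<1$ we obtain $\PP(H^0(L)^\vee\oplus\C^r)$. Crossing $\kappa=l$ replaces a $\PP^{l-1}$-bundle over $\mathrm{Sym}^lC$, contained in $\{w=0\}$, by a $\PP^{M+r-2l-1}$-bundle. The first crossing gives $W_1$, and the crossings with $2\le l\le k$ are small. By \eqref{anticanonical}, $W=W(k+\frac13)$ is Fano. Its odd Betti numbers add up to
\[
\sum_{l=1}^k2l\,(3k+1-3l)=k^2(k+1).
\]
The fixed components are $\{w=0\}$ and one copy of $\mathrm{Sym}^lC$ for each $0\le l\le k$ and each $i$. Up to a common sign and shift, $-K_W$ has weights $0$ and $m_i(3k+1-3l)$ on them.
\end{proof}

\subsection{A model over the base}\label{model}

Return to $\pi:X\to B$. Replace $L$ by a large power, of degree $M\geq7$, so that $X$ embeds in $\PP(V)$ for the vector bundle $V=(\pi_*L)^\vee$. Let $\mathbb L$ be the Hodge line bundle on $B$. By (2), $K_X=\pi^*(K_B+\mathbb L)$.

Let $\mathfrak B$ be the stack of smooth or irreducible nodal genus one curves with a line bundle of degree $M$, and let $\mathfrak C$ be its universal curve. Both are smooth. The nodal locus of $\mathfrak B$ is a single point of codimension one. Since $X$ is smooth, the classifying map $B^\circ\to\mathfrak B$ is smooth along that locus.

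\begin{lem}\label{Y}
There are a smooth stack $\mathfrak Y$, projective over $\mathfrak B$, and a smooth projective variety $Y\to B$, with fibrewise $T$-actions and relatively ample classes $A$, such that the following hold.
\begin{enumerate}
\item[(a)] Over smooth curves, $\mathfrak Y$ is the family of the varieties $W$, and $A|_W=-mK_W$ for some $m>0$.
\item[(b)] Over $B^\circ$, the pair $(Y,A)$ is the pullback of $(\mathfrak Y,A)$.
\item[(c)] The curves $C_i$ extend to fixed components $\iota_i:X\to Y$, for $i=1,\dots,r$.
\end{enumerate}
One pair $(\mathfrak Y,A)$ can be used for any finite set of fibrations of degree $M$.
\end{lem}

\begin{proof}
Let $Y_0$ be the closure of the image of $\mathrm{Bl}_X\PP(V\oplus\mathcal O^r)$ under the relative linear system of $a(3\mathsf E+(3k+1)\mathsf D)$, where $a\gg0$. Over the smooth fibres it is the family of the $W$. The linear system contains the relatively very ample system $|(3a+1)\mathsf H-\mathsf E|$ multiplied by a power of $w_i$. So $O=\bigcup_i\{w_i\ne0\}$ embeds in $Y_0$ as a smooth open set over all of $B$, and it contains the $r$ copies of $X$.

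Make the same construction over $\mathfrak B$. Obtain $\mathfrak Y$ by equivariant resolution, blowing up an ideal supported on the singular locus. Pull this ideal back to $Y_0|_{B^\circ}$, and extend it to an invariant ideal on $Y_0$ that is trivial on $O$. Its blow-up is smooth over $B^\circ$ and along $O$. Let $Y$ be an equivariant resolution of the remaining singularities. A sufficiently divisible multiple of a relatively ample class on $\mathfrak Y$, formed from the class of $Y_0$ and the exceptional divisor, extends to a relatively ample class on $Y$.
\end{proof}

\section{Ramanujan identities on the spectral curve}\label{sec3}

This section concerns only $W$. Let $\xi$ be an equivariant lift of $c_1(W)$ and take $t=\xi\log P$. Since $W$ is Fano, its correlators lie in $\C[\lambda,P]$, where both variables have degree one. Put $x=P/\lambda$.

\subsection{The spectral curve}

We apply Proposition \ref{loc} to $C_1,\dots,C_r$ simultaneously. \emph{From now on every scalar is an $r$-tuple, with one entry for each $i$.} We drop the subscript $F$. The coefficient of $\pt$ in $\sigma$ is written $\log q$. From the degrees of the normal bundles,
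\begin{equation}\label{mirror}
q^{1/M}=(x/m_i)^3\,(1+O(x))\in\C[[x]] .
\end{equation}
Let $\vv$ be the $H^0$-component of $R^{-1}(0)1$.

On the image of $\Pi(0)$, the operator $\xi\star{}$ has a single eigenvalue $p$. By Proposition \ref{fano}, that image is the whole generalized eigenspace. Define
\[
K=\C(\lambda,P)[p],\qquad K^0=\C(x)[p/\lambda].
\]
These rings are finite products of fields, and $K^0$ is the degree zero part of $K$. An element with no zero entry is invertible. Each entry of $p$ is a double eigenvalue on $H^{\rm odd}$. So the square of the minimal polynomial of $p$ divides the characteristic polynomial there, and
\begin{equation}\label{rank}
n_0:=\dim_{\C(x)}K^0\le\tfrac12k^2(k+1).
\end{equation}
The \emph{spectral curve} $\Sigma$ is the smooth projective curve, possibly disconnected, whose ring of rational functions is $K^0$.

\subsection{A nilpotent flow}

Pull a basis of $H^1(C)$ back to $\mathsf E$, push it forward to $W_1$, and transfer it to $W$ through an equivariant common resolution. We obtain classes $\zeta_1,\zeta_2\in H^3_T(W)$ whose restrictions to $C_i$ are $\lambda$ times a basis of $H^1(C_i)$. Deform the base point by solving
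\[
\dot t=\gamma:=\zeta_1\star_t\zeta_2
\]
in a formal variable $s$, where a dot denotes $\partial_s$. Since the $\zeta_j$ are odd, $\gamma\star\zeta_j=0$ and $\gamma\star\gamma=0$. In particular $\dot\sigma$ is nilpotent, so $\dot\sigma=c\cdot\pt$ with $c=\partial_s\log q$. Put
\[
g_2=c^2E_4(q),\qquad g_3=c^3E_6(q).
\]

\begin{prop}\label{flow}
At $s=0$ the following hold.
\begin{enumerate}
\item[(a)] $c\vv^2\in K^\times$.
\item[(b)] Let $\alpha$ be an even class with coefficients in $K$, and write $R^{-1}\alpha=a(z)+b(z)\,\pt$. Then $a(0)\in\vv K$. If $a(0)=0$, then $b(0)\in\vv^{-1}K$ and $a'(0)\in\vv(K+KcE_2)$.
\item[(c)] The elements $g_2,g_3$ lie in $K$. They are homogeneous of degrees $4$ and $6$, and integral over $\C[\lambda,P]$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cS\subset K[[s]]$ be the ring generated by $K$ and $\C[\lambda,P][[s]]$. Its elements have bounded denominators.

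\paragraph{Step One: The projector.}
Put $\partial=P\partial_P$, $\mathsf A=(\partial t)\star{}$ and $\mathsf N=\gamma\star{}$. Flatness gives $\dot{\mathsf A}=\partial\mathsf N$. Let $e$ be any spectral projector of $\mathsf A$ over an algebraic closure. It commutes with $\mathsf A$ and $\mathsf N$, and its derivatives are off-diagonal. Therefore
\[
\partial_s\tr(e\mathsf A)=\tr(e\,\partial\mathsf N)=\partial\tr(e\mathsf N)=0 .
\]
So the eigenvalues of $\mathsf A$ do not depend on $s$. Both $\Pi(0)$ and the inverse required in Lemma \ref{projector} are then given by polynomials in $\mathsf A$ over $K$. Hence $\Pi$ has entries in $\cS[[z]]$.

\paragraph{Step Two: Genus zero.}
Let $\rho=(\Pi(0)\zeta_1,\zeta_2)$. It is independent of $s$, because $z\dot\Pi=[\mathsf N,\Pi]$ and $\mathsf N\zeta_j=0$. It has nonzero entries at $P=0$, so $\rho\in K^\times$. Since $\Pi(0)$ is multiplication by an idempotent, $\rho=(\Pi(0)\gamma,1)=c\vv^2$. This proves (a) and gives $\dot c/c=-2\dot\vv/\vv$.

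The Gram determinant of $\Pi1$ and $\Pi\gamma$ is $-\rho^2$ at $z=0$. These two vectors thus form an $\cS[[z]]$-basis of the even part of the image of $\Pi$. Write $R^{-1}1=v(z)+v^\dagger(z)\,\pt$, so that $v(0)=\vv$. From $\gamma=-z\nabla_s1$ and $\dot\gamma=\nabla_s\gamma$ we get
\begin{equation}\label{frame}
\begin{aligned}
R^{-1}\gamma&=-z\dot v+(cv-z\dot v^\dagger)\,\pt,\\
R^{-1}\dot\gamma&=-z\ddot v+(\dot cv+2c\dot v-z\ddot v^\dagger)\,\pt .
\end{aligned}
\end{equation}
If $\alpha$ is even, defined over $\cS$, and $\Pi(0)\alpha=0$, expand $z^{-1}\Pi\alpha$ in the above basis. This shows that the coefficient of $z\cdot1$ in $R^{-1}\alpha$ lies in $\vv\cS$. The observation applies to $\dot\gamma$, because $\dot\rho=0$, and it applies to $\gamma-\Pi(0)\gamma$. Define $\mu$ so that the coefficient of $z\cdot 1$ in $R^{-1}(z)R(0)\pt$ is $-\mu$. We obtain
\begin{equation}\label{mu}
\ddot\vv/\vv\in\cS,\qquad c\mu-\dot\vv/\vv\in\cS .
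\end{equation}

\paragraph{Step Three: Genus one.}
Apply Proposition \ref{loc}(c) to $\langle\Pi(\psi)\gamma\rangle^t_1\in\cS$. Only the component $C_i$ contributes. On it $\langle\pt\rangle_1=-E_2/24$ and $\langle\psi\rangle_1=0$, and the terms with $\mathsf T$ vanish for dimension reasons. The smooth graph gives $-cE_2/24$, and the graph with a loop gives $c\mu/2$. By \eqref{mu},
\[
g_1:=cE_2-12\dot\vv/\vv\in\cS .
\]
Part (b) now follows from \eqref{frame} by expanding $\Pi\alpha$ in the basis $\Pi1,\Pi\gamma$.

\paragraph{Step Four: Ramanujan identities.}
These identities, together with $\dot c/c=-2\dot\vv/\vv$, read
\[
g_2=g_1^2-12\dot g_1-144\,\ddot\vv/\vv,\qquad
3\dot g_2=g_1g_2-g_3,\qquad 2\dot g_3=g_1g_3-g_2^2 .
\]
Hence $g_2,g_3\in\cS$. Moreover $\delta=g_2^3-g_3^2$ has nonzero entries and satisfies $\dot\delta=g_1\delta$.

Take a discrete valuation on a factor of $K$ that is nonnegative on $\C[\lambda,P]$. Its minimum over the coefficients in $s$ defines a valuation $\val$ on that factor of $\cS$, and $\partial_s$ does not lower $\val$. The equation for $\delta$ gives $\val g_1\ge0$. The equations for $\dot g_2$ and $\dot g_3$ then give
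\[
2\val g_2\ge\val g_3\ge\val g_2 .
\]
Both values are therefore nonnegative, which proves integrality at $s=0$. Finally, $\gamma$ has degree three there, so $c$ has degree two.
\end{proof}

\subsection{The degree bound}

From now on $s=0$. Let $\F\subset\C((q^{1/M}))$ be the field of series that become elements of $K^0$ under the $r$ substitutions \eqref{mirror}. It contains $j=1728g_2^3/(g_2^3-g_3^2)$.

\begin{prop}\label{bound}
$[\F:\C(j)]\le\frac9{16}M^2$.
\end{prop}

\begin{proof}
By Proposition \ref{flow}(c), $g_2$ and $g_3$ are regular sections of $x^*\mathcal O(4)$ and $x^*\mathcal O(6)$ on $\Sigma$. So $j$ has degree at most $12n_0$ on $\Sigma$.

Let $\Sigma'$ be the smooth projective curve with function field $\F$. The $r$ entries give $r$ distinct points of $\Sigma$ with local coordinate $x$. They all map to the point $q=0$ of $\Sigma'$, with ramification index at least three by \eqref{mirror}. Thus $\Sigma\to\Sigma'$ has degree at least $3r$, and \eqref{rank} gives
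\[
[\F:\C(j)]\le\frac{12n_0}{3r}\le\frac{2k^2(k+1)}r .
\]
The right side is $(M^2-1)/2$ for $M=2k+1$, and $\frac{M^2}2\cdot\frac{k^2}{k^2-1}$ for $M=2k+2$. Since $k\ge3$, the claim follows.
\end{proof}

\section{Quasi-modularity via the generic fibre}\label{sec4}

We now apply Proposition \ref{loc} to the $r$ copies of $X$ in the variety $Y$ of Lemma \ref{Y}. The symbols $R,\Pi,\sigma$ refer to $Y$, while $q,c,\vv,p$ keep their meaning from Section \ref{sec3}.

\subsection{The coefficient ring}

Give a curve class $\beta$ on $Y$, with image $\bd$ on $B$, the Novikov weight
\[
P^{c_1(Y)\cdot\beta}\;y^{(A-mc_1(Y))\cdot\beta}\;u^{\bd}.
\]
Curves in smooth fibres do not involve $y$. Let $\Lambda$ be the ring of series $\sum a_{ef}P^ey^f$ over $\C[\lambda^{\pm1/2}]$ that have finitely many terms with $me+f$ below any given bound. Let $\mathcal R\subset\Lambda$ consist of the series over $\C[\lambda^{\pm1}]$ in which $e$ is bounded above. In an element of $\mathcal R$, the coefficient of each power of $y$ is a Laurent \emph{polynomial} in $\lambda$ and $P$.

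Since $Y$ is proper, its equivariant invariants are polynomials in $\lambda$. By homogeneity, its correlators and the matrix $\mathsf S$ have coefficients in $\mathcal R[[u]]$. Define
\[
\K=\operatorname{Frac}(\mathcal R)[p],\qquad \varepsilon=E_2E_4/E_6,\qquad \K'=\K[\varepsilon].
\]
The ring $\K$ is a finite product of fields, stable under $\partial_\lambda$ and $\partial_P$. Note that $cE_2=\varepsilon g_3/g_2$.

The next lemma is the reason that no positivity is needed along the singular fibres.

\begin{lem}\label{descent}
The element $\varepsilon$ is transcendental over each factor of $\K$. If $f\in\K'$ is a quotient of series not involving $y$, then $f\in K[\varepsilon]$.
\end{lem}

\begin{proof}
Write $af=\sum b_l\varepsilon^l$ with $0\ne a\in\mathcal R$ and $b_l\in\mathcal R[p]$. Clear the denominator of $f$, and compare the coefficients of a power of $y$ that occurs in $a$. Since $p$ and $\varepsilon$ do not involve $y$, this gives $f\in K[\varepsilon]$. In the same way, an algebraic relation for $\varepsilon$ over $\K$ gives one over $K$. But $K$ is algebraic over $\C(\lambda,j)$, and $E_2,E_4,E_6$ are algebraically independent.
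\end{proof}

\subsection{Curves in the fibres}

We write $u=0$ for the operation of discarding all terms with $\bd\neq0$. For $a\in K$ put
\[
\Xi=\sum_i\iota_{i*}\circ(1+a\f),\qquad G=R^{-1}\Xi .
\]
The operator $G$ is invertible, as is seen from the leading term of $R$.

\begin{lem}\label{universal}
At $u=0$ the following hold.
\begin{enumerate}
\item[(a)] The class $\sigma$ and the operators $R,G$ restrict on a smooth fibre to the corresponding objects for $W$.
\item[(b)] The $H^2$-component of $\sigma$ is
\[
\w\log q+\pi^*\big(\log u+c_1(B)\log P+h\big),\qquad h=h_1\,c_1(\pi_*L)+h_2\,c_1(\mathbb L),
\]
where the scalars $h_1,h_2$ depend only on $(\mathfrak Y,A)$.
\item[(c)] Modulo operators that raise degree, each coefficient of $G$ in $z$ is a linear combination of $\f,\p_0,\p_1,\p_2$ and the operators $\pi^*b\cdot\f$ with $b\in H^2(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
At $u=0$ every curve lies in a fibre. The operators in Proposition \ref{loc}(b) are then correspondences over $B$, that is, Borel--Moore classes on fibre products over $B$. In genus zero $H^1(\mathcal O)=0$, so their virtual classes commute with the base change $B^\circ\to\mathfrak B$ and with restriction to a smooth fibre. The recursion in Proposition \ref{loc}(b) passes these properties to $\sigma$, $R$ and $G$. This proves (a). It also shows that over $B^\circ$ these objects are pulled back from $\mathfrak B$, apart from the displayed terms $\log u$ and $c_1(B)\log P$.

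The locus of smooth curves in $\mathfrak B$ is a gerbe over $\mathcal M_{1,1}$, whose group is a central extension of a finite group by $\C^*$. So its $H^2$ is spanned by $c_1(\pi_*L)$. Its cohomology with coefficients in $H^1$ of the fibre vanishes, because of the automorphism $-1$. In each of $\mathfrak C$ and $\mathfrak C\times_{\mathfrak B}\mathfrak C$, the preimage of the nodal locus is an irreducible divisor of class $12c_1(\mathbb L)$. By the Leray spectral sequence, $H^2(\mathfrak C)$ is spanned by $L$, $c_1(\pi_*L)$ and $c_1(\mathbb L)$. Likewise, the Borel--Moore classes of codimension one on $\mathfrak C\times_{\mathfrak B}\mathfrak C$ are spanned by the diagonal, the two copies of $L$, and classes from the base.

By flatness, $X\times_BX$ is irreducible of dimension $\dim X+1$. Its fundamental class acts as $\f$, and its classes of codimension at least two raise degree. The complement of $B^\circ$ has preimage of codimension at least two in both $X$ and $X\times_BX$. So it does not affect classes of codimension one, and (b) and (c) follow.
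\end{proof}

\subsection{The structure of the $R$-matrix}

\begin{prop}\label{normal}
There is a scalar $\varpi$, depending only on $W$, with $\varpi^2\in cK^\times$ and the following properties. Put
\[
\mathcal V=\bigoplus_{l=0}^2\varpi^l\,\p_lH^*(X)\otimes\K'[[u]] .
\]
\begin{enumerate}
\item[(a)] The operator $R$ maps $\vv\mathcal V[[z]]$ isomorphically onto $\Pi\big(H_T^*(Y)\otimes\K'[[z,u]]\big)$, and $\Pi$ has entries in $\K[[z,u]]$.
\item[(b)] Let $\sigma_+$ be $\sigma$ minus the $H^0$- and $H^2$-components of $\sigma|_{u=0}$. Then $\sigma_+\in\mathcal V$.
\item[(c)] The class $P\partial_Ph$ lies in $H^2(B)\otimes\K$.
\end{enumerate}
\end{prop}

\begin{proof}
We say that an operator is \emph{defined over} a ring if all its coefficients in $z$ and $u$ have entries in that ring.

\paragraph{Step One: An algebraic frame.}
Take a linear combination $\xi'$ of the classes $\iota_{i*}1$ whose restrictions to points of the $r$ copies of $X$ are distinct and nonzero. At $u=0$ the quantum product of $X$ does not lower degrees, since $K_X$ is a pullback. Hence $\xi'\star{}$ has a single eigenvalue on the image of $\Pi(0)$, and this image is a generalized eigenspace. The eigenvalue is computed on $W$, so it lies in $K$.

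Deform $t$ by $s'\xi'$. Hensel's lemma and Lemma \ref{projector}, applied over $\K[[s',u]]$ with $\partial=\partial_{s'}$, show that $\Pi$ is defined over $\K$. So are $RG=\Pi\Xi$ and its Gram operator $G(-z)^*G(z)$. It follows that $G^{-1}\nabla_\partial G$ is defined over $\K$ for each Novikov derivation $\partial$.

\paragraph{Step Two: The direction of $\lambda$.}
On $H^*(X)$ write $z\nabla_{\partial_\lambda}=\ell+\Theta$, where $\ell$ is the scalar part at $u=0$. Then $\Theta$ is nilpotent modulo $(z,u)$, and
\[
\exp(\ell+\Theta)=\exp\Big(\ell+\frac z2\partial_\lambda\ell+\frac{z^2}6\partial_\lambda^2\ell+\cdots\Big)\exp\Theta .
\]
By Proposition \ref{loc}(d), $G^{-1}\exp(\ell+\Theta)G$ is defined over $\K$. Its trace modulo $(z,u)$ shows that $e^\ell\in\K^\times$, so the derivatives of $\ell$ lie in $\K$. Therefore $G^{-1}(\exp\Theta)G$ is defined over $\K$, and so is its logarithm $G^{-1}\Theta G$.

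\paragraph{Step Three: The leading term.}
Choose an ample class $H$ on $B$ with $H\cdot\bd>\dim X+1$ for all nonzero effective $\bd$. If an operator $\phi$ raises degree by $d$, give $z^lu^\bd\phi$ the \emph{order} $l+d+H\cdot\bd$.

By Proposition \ref{flow}(b) we can choose $a\in K$, of degree one, so that $G(0)\pt$ is a multiple of $\pt$ on a smooth fibre. By Lemma \ref{universal}, $G$ then has no terms of negative order, and its part of order zero is
\[
DG_0,\qquad D=\alpha_0\p_0+\alpha_1\p_1+\alpha_2\p_2,\qquad G_0=1+(\pi^*b+ez)\f .
\]
The scalars $\alpha_l$ and $e$ are read off on $W$. Proposition \ref{flow}(b) gives $\alpha_0\in\vv K^\times$, $\alpha_2\in\vv^{-1}K^\times$ and $e\in K[\varepsilon]$. The Gram operator on the fibre gives $\alpha_1^2\in K^\times$. On $X$, the Gram operator has order zero part $D^*D+2\alpha_0\alpha_2\,\pi^*b\,\f$, so $b$ is defined over $\K$. Thus $G_0$ is defined over $\K'$.

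Put $\varpi=\alpha_1/\vv$. Then $\varpi^2\in cK^\times$ and $\vv\mathcal V=D\big(H^*(X)\otimes\K'[[u]]\big)$.

For $\partial=P\partial_P$, the class $G(0)^{-1}(\partial\sigma\star G(0)1)$ is defined over $\K$. At $u=0$ its $H^2$-component is
\[
(1-\pi^*b\,\f)\Big(\frac{\alpha_0}{\alpha_2}(\partial\log q)\,\w+\pi^*(c_1(B)+\partial h)\Big).
\]
This proves (c).

\paragraph{Step Four: The higher terms.}
Let $\mathcal E=\lambda\partial_\lambda+P\partial_P-\partial_H$, where $\partial_Hu^\bd=(H\cdot\bd)u^\bd$. Write
\[
\widetilde G=D^{-1}GG_0^{-1}=1+\sum_{n>0}\widetilde G_n
\]
according to order. Homogeneity gives $\mathcal E\widetilde G_n=-n\widetilde G_n$. Let $\sigma'$ be $\mathcal E\sigma$ minus its scalar part at $u=0$, and put $U=z^{-1}D^{-1}(\sigma'\star)D$. The operator $U$ has no terms of negative order. Its order zero part is $U_0=z^{-1}(c_1(X)-\pi^*H)$, since classes from $B$ commute with $D$.

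Steps One and Two give $\mathcal E\widetilde G=U\widetilde G-\widetilde GV$, where $zV$ is defined over $\K'$. In order $n>0$ this equation reads
\[
n\widetilde G_n+[U_0,\widetilde G_n]+U_n=V_n-\sum_{0<l<n}\big(U_l\widetilde G_{n-l}-\widetilde G_{n-l}V_l\big).
\]
Here $\widetilde G_n$ is a polynomial in $z$, while $U_0$ and $U_n$ are multiples of $z^{-1}$. The nonnegative powers of $z$ determine the coefficients of $\widetilde G_n$, from the highest one down. The power $z^{-1}$ then determines $U_n$. By induction, $\widetilde G$ and $zU$ are defined over $\K'$.

The statement for $\widetilde G$ gives (a). Applying $zU$ to $1$ gives $\sigma'\in\mathcal V$. The derivation $\mathcal E$ multiplies the component of $\sigma_+$ in $u^\bd H^{2d}(X)$ by the nonzero number $1-d-H\cdot\bd$. This gives (b).
\end{proof}

\begin{prop}\label{algebraic}
Let $\mathcal C$ be the correlation function \eqref{corr}, with $\mathrm{wt}$ as in Theorem \ref{main}. Then
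\[
\varpi^{\mathrm{wt}}\,e^{h\cdot\bd}\,\mathcal C\in\K' .
\]
\end{prop}

\begin{proof}
Restrict $1-\Pi(z)$ to the image of $1-\Pi(0)$ and divide by the square root of its Gram operator. This gives an isometry $R'$ onto the image of $1-\Pi(z)$, defined over $\K$. The operator $(R\oplus R')^{-1}\mathbf R$ is block diagonal, and it is the identity on $H^*(X)$. Graph sums define a group action. So the vertex terms \eqref{vertex} of $X$ are obtained from the correlators of $Y$ by the graph sum for $(R\oplus R')^{-1}$. By Proposition \ref{normal}(a), they lie in $\K'[[u]]$ for inputs in $\vv\mathcal V[\psi]$.

The same proposition gives $\mathsf T\in\mathcal V[[z]]$. At $u=0$ each term of $\mathsf T$ has degree at least two, counting $z$ and the cohomological degree. The virtual dimension for $X$ depends on $\beta$ only through $\bd$. Hence translation by $-\mathsf T$ is a finite sum in each power of $u$. Performing it, we find
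\begin{equation}\label{member}
\vv^{2-2g}\langle a_1,\dots,a_n\rangle_g^\sigma\in\K'[[u]]\qquad\text{for }a_j\in\mathcal V[\psi].
\end{equation}
In particular, $\mathcal V$ is closed under $\star$. The derivative of an ancestor correlator in the direction of a class $\alpha$ is
\[
\langle a_1,\dots,a_n,\alpha\rangle_g^\sigma-\sum_j\big\langle a_1,\dots,[\alpha\star a_j/\psi]_+,\dots,a_n\big\rangle_g^\sigma ,
\]
where $[\ \cdot\ ]_+$ discards negative powers. So all derivatives in directions from $\mathcal V$ also satisfy \eqref{member}. By Proposition \ref{normal}(b) and Taylor's formula, \eqref{member} holds at $\sigma-\sigma_+$. The Taylor series is again finite in each power of $u$.

At that point Lemma \ref{universal}(b) and the divisor equation give $\beta$ the weight $q^{\w\cdot\beta}e^{h\cdot\bd}P^{c_1(B)\cdot\bd}u^\bd$. Take the coefficient of $u^\bd$, and use $\vv^{-2}\in\varpi^2K^\times$.
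\end{proof}

\subsection{Comparison with the rational elliptic surface}

Let $S\to\PP^1$ be a rational elliptic surface with twelve nodal fibres, a section $\mathsf s$ and fibre class $F$. The orthogonal complement of $\mathsf s$ and $F$ is $E_8(-1)$. Take $L=M\mathsf s+\nu$, where $\nu\in E_8$ is either zero or a root. We use the same $(\mathfrak Y,A)$ for these two pairs and for $X$.

The effective classes of degree one over $\PP^1$ are $\beta=\mathsf s+\ell+(\frac12|\ell|^2+d)F$, with $\ell\in E_8$ and $d\ge0$. By Bryan and Leung \cite{BL}, their genus zero invariant is the coefficient of $q^d$ in $\prod_{n\ge1}(1-q^n)^{-12}$. We have $\w\cdot\beta=d-\frac12+\frac12|\nu/M-\ell|^2$, and so
\[
\mathcal C_\nu:=\LL F,F,F\RR_{0,1}=\eta^{-12}\sum_{v\in E_8+\nu/M}q^{|v|^2/2}.
\]
This form has weight $-2$ on $\Gamma^1(M)$, with a character that is trivial on $\Gamma(2M^2)$ \cite[Theorem 1.3]{EZ}.

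When $\nu$ is a root, the class $\nu+\frac2MF$ has weight one. Inserting it multiplies $\mathcal C_\nu$ by
\begin{equation}\label{phi}
\phi=\sum_{v\in E_8+\nu/M}\langle v,\nu\rangle q^{|v|^2/2}\Big/\sum_{v\in E_8+\nu/M}q^{|v|^2/2}.
\end{equation}
By Appendix \ref{app}, $\phi$ is a meromorphic modular form of weight one for $\Gamma^1(M)$.

\begin{lem}\label{test}
The elements $\theta_\nu=\varpi^{-2}e^{h\cdot[\PP^1]}\mathcal C_\nu$ lie in $\K^\times$, and $\varpi\phi\in K^\times$. The field $\F$ is the field of modular functions for $\Gamma^1(M)$.
\end{lem}

\begin{proof}
Proposition \ref{algebraic} gives $\theta_\nu\in\K[\varepsilon]$. By Proposition \ref{flow}(c), a modular form of weight $l$ becomes algebraic over $K$ after multiplication by $\varpi^l$. Put $\partial=P\partial_P$. Together with Proposition \ref{normal}(c), this shows that $\partial\theta_\nu/\theta_\nu$ is algebraic over $\K$. As $\varepsilon$ is transcendental, this ratio lies in $\K$.

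On the other hand, the Ramanujan identities give
\[
\partial\varepsilon\in\tfrac1{12}(\partial\log j)\,\varepsilon^2+K\varepsilon+K .
\]
So $\partial$ raises the degree of every nonconstant polynomial in $\varepsilon$. Hence $\theta_\nu\in\K^\times$.

Next, $\varpi\phi\,\theta_\nu\in\K'$ by Proposition \ref{algebraic}. Lemma \ref{descent} then gives $\varpi\phi\in K[\varepsilon]$. This element is algebraic over $K$, so it lies in $K^\times$.

It follows that $\phi^2E_4/E_6\in\F$. By Lemma \ref{generator}, $\F$ contains the field of modular functions for $\Gamma^1(M)$. The degree of that field over $\C(j)$ is
\[
\frac{M^2}2\prod_{l\mid M,\ l\text{ prime}}(1-l^{-2})>\frac{3M^2}{\pi^2}>\frac12\cdot\frac9{16}M^2 .
\]
By Proposition \ref{bound}, $\F$ cannot be a proper extension of it.
\end{proof}

\subsection{Quasi-modularity of the correlation functions}

\begin{proof}[Proof of Theorem \ref{main}]
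Attach to $\bd$ the vector $(c_1(\pi_*L)\cdot\bd,\ c_1(\mathbb L)\cdot\bd)\in\Z^2$. By Grothendieck--Riemann--Roch,
\[
c_1(\pi_*L)=\tfrac12\pi_*L^2+(1-\tfrac M2)\,c_1(\mathbb L).
\]
For the two polarizations of $S$, the vectors of $[\PP^1]$ have second entry $1$, and their first entries differ by $1$. So they form a basis of $\Z^2$. Let $(a,b)$ be the coordinates of the vector of $\bd$ in this basis, and put
\[
f=\frac{\mathcal C}{\mathcal C_0^a\,\mathcal C_\nu^b\,\phi^{\mathrm{wt}+2a+2b}}
=\frac{\varpi^{\mathrm{wt}}e^{h\cdot\bd}\,\mathcal C}{\theta_0^a\,\theta_\nu^b\,(\varpi\phi)^{\mathrm{wt}+2a+2b}} .
\]
The second equality holds because $h_1$ and $h_2$ are the same for all three pairs.

In the first expression the contributions of $\pi_*L^2$ to the exponents cancel, so $f\in\C((q^{1/M}))$. The second expression lies in $\K'$ by Proposition \ref{algebraic} and Lemma \ref{test}. Lemma \ref{descent} and homogeneity give $f=\sum f_l\varepsilon^l$ with $f_l\in K^0$.

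Each entry of $f_l$ is a series in $q^{1/3M}$ that is algebraic over $\C(j)$. An expansion of $f$ in powers of $\varepsilon$ with such coefficients is unique. So these series are independent of $i$ and of the choice of a cube root of $q^{1/M}$. This means that $f_l\in\F$. By Lemma \ref{test}, $\mathcal C$ is a meromorphic quasi-modular form of weight $\mathrm{wt}$ for $\Gamma^1(M)$. Its character is that of $\mathcal C_0^a\mathcal C_\nu^b$.

Finally, $\mathcal C$ and its expansion in powers of $E_2$ do not depend on the power of $L$ chosen in Section \ref{model}. Take $M=e_1N$ and $M=e_2N$, with $e_1,e_2$ large and coprime. The groups $\Gamma^1(e_1N)$ and $\Gamma^1(e_2N)$ generate $\Gamma^1(N)$. The groups $\Gamma(2e_1^2N^2)$ and $\Gamma(2e_2^2N^2)$ generate $\Gamma(2N^2)$. Hence a nonzero $\mathcal C$ transforms under $\Gamma^1(N)$ with a character that depends only on $\bd$ and is trivial on $\Gamma(2N^2)$.
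\end{proof}

\appendix
\section{A generator for the field of modular functions}\label{app}

\begin{lem}\label{generator}
For $M\ge7$, the series \eqref{phi} is a meromorphic modular form of weight one for $\Gamma^1(M)$. The functions $j$ and $\phi^2E_4/E_6$ generate the field of modular functions for this group.
\end{lem}

\begin{proof}
Put $\zeta=e^{2\pi\sqrt{-1}z}$. The theta series
\[
\vartheta=\sum_{\ell\in E_8}q^{|\ell|^2/2}\zeta^{\langle\ell,\nu\rangle}
=1+(\zeta^2+56\zeta+126+56\zeta^{-1}+\zeta^{-2})q+\cdots
\]
is a Jacobi form of weight $4$ and index $1$. Define
\[
\phi_{(a,b)}=\frac{2a}M+\zeta\partial_\zeta\log\vartheta\,\Big|_{z=(a\tau+b)/M}.
\]
By the Jacobi transformation laws, this depends only on $(a,b)$ modulo $M$, and $\phi_{(a,b)}|_1\gamma=\phi_{(a,b)\gamma}$ for $\gamma\in\mathrm{SL}_2(\Z)$. The first assertion follows, since
\[
\phi=\phi_{(1,0)}=\frac2M-2q^{1-2/M}-56q^{1-1/M}+O(q).
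\]

Suppose that $\gamma$ has first row $(a,b)$ and fixes $\phi^2E_4/E_6$. Then $\phi_{(a,b)}=\pm\phi$. The exponent $1-1/M$ forces $a$ to be prime to $M$, so we may take $|a|<M/2$. Then $a\nu/M$ is the unique shortest vector in its coset, and $\phi_{(a,b)}$ has constant term $2a/M$. Hence $a=\pm1$.

After changing the sign of $\gamma$ we have $a=1$ and $\phi(\tau+b)=\phi(\tau)$. The exponent $1-1/M$ now gives $M\mid b$. So the stabilizer of $\phi^2E_4/E_6$ is $\pm\Gamma^1(M)$, and the second assertion follows from Galois theory.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} M. Alim and E. Scheidegger, \emph{Topological strings on elliptic fibrations}, arXiv:1205.1784.
\bibitem{BL} J. Bryan and N. C. Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. 13 (2000).
\bibitem{CGL} H.-L. Chang, S. Guo and J. Li, \emph{Polynomial structure of Gromov--Witten potential of quintic 3-folds}, Ann. of Math. 194 (2021).
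\bibitem{CG} T. Coates and A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem{CGT} T. Coates, A. Givental and H.-H. Tseng, \emph{Virasoro constraints for toric bundles}, arXiv:1508.06282.
\bibitem{CKS} C. F. Cota, A. Klemm and T. Schimannek, \emph{Topological strings on genus one fibered Calabi--Yau 3-folds and string dualities}, arXiv:1910.01988.
\bibitem{EZ} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.
\bibitem{Giv} A. Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).
\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem{GJR} S. Guo, F. Janda and Y. Ruan, \emph{All genus Landau--Ginzburg/Calabi--Yau correspondence for quintic 3-folds}, arXiv:2612.38690.
\bibitem{HKK} M.-x. Huang, S. Katz and A. Klemm, \emph{Topological string on elliptic CY 3-folds and the ring of Jacobi forms}, arXiv:1501.04891.
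\bibitem{Ir} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).
\bibitem{KSS} J. Knapp, E. Scheidegger and T. Schimannek, \emph{On genus one fibered Calabi--Yau threefolds with 5-sections}, arXiv:2107.05647.
\bibitem{Mu} V. Mu\~noz, \emph{Quantum cohomology of the moduli space of stable bundles over a Riemann surface}, Duke Math. J. 98 (1999).
\bibitem{OP1} G. Oberdieck and A. Pixton, \emph{Holomorphic anomaly equations and the Igusa cusp form conjecture}, Invent. Math. 213 (2018).
\bibitem{OP2} G. Oberdieck and A. Pixton, \emph{Gromov--Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations}, Geom. Topol. 23 (2019).
\bibitem{OkP} A. Okounkov and R. Pandharipande, \emph{Gromov--Witten theory, Hurwitz theory, and completed cycles}, Ann. of Math. 163 (2006); \emph{Virasoro constraints for target curves}, Invent. Math. 163 (2006).
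\bibitem{PS} B. Pioline and T. Schimannek, \emph{Revisiting the quantum geometry of torus-fibered Calabi--Yau threefolds}, arXiv:2510.23722.
\bibitem{SZ} Y. Shen and J. Zhou, \emph{LG/CY correspondence for elliptic orbifold curves via modularity}, J. Differential Geom. 109 (2018).
\bibitem{Th} M. Thaddeus, \emph{Stable pairs, linear systems and the Verlinde formula}, Invent. Math. 117 (1994).
\end{thebibliography}

\end{document}
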